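\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Finite-Time Blow-Up for the Incompressible Euler--Arnold Equations\\
of Every Subcritical Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Geodesics of the right-invariant $H^s$ metric on the volume-preserving
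diffeomorphisms of $\R^d$ solve a regularized Euler equation, and conservation of
energy prevents singularities when $s\ge\frac d2+1$. We prove that this threshold
is sharp: for every $d\ge2$ and every $0<s<\frac d2+1$, there is a finite-energy
$C^{1,\alpha}$ solution which becomes singular in finite time. When also
$s>1-\frac d4$, the solution lies in a Sobolev space where the equation is locally
well-posed.
\end{abstract}

\tableofcontents

\section{Introduction}

A natural way to regularize the incompressible Euler equation while keeping its
geometry is to replace the kinetic energy by a stronger Sobolev norm. How strong
must that norm be to rule out singularities? We answer this question in every
dimension for solutions of finite regularity. Our singular solutions are made of
infinitely many vortex rings, which travel down the axis of symmetry and turn
outward at smaller and smaller distances from the origin. Each ring is weak
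compared with the strain generated by all the larger ones. We specify each ring at
the time when it turns, and we recover the initial data from a fixed point theorem.

\subsection{The equation}

Let $d\ge2$, $s>0$ and $A=(1-\Delta)^s$. We study
\begin{equation}\label{EA}
\partial_tm+u\cdot\nabla m+(\nabla u)^Tm+\nabla P=0,\qquad m=Au,\qquad \dv u=0
\end{equation}
on $\R^d$. In the framework of Arnold \cite{Arnold} and Ebin and Marsden \cite{EM},
this is the geodesic equation of the right-invariant $H^s$ metric on the group of
volume-preserving diffeomorphisms. The case $s=0$ is the Euler equation, and $s=1$
is the Euler-$\alpha$ equation of Holm, Marsden and Ratiu \cite{HMR}. Write
$[u,\zeta]=u\cdot\nabla\zeta-\zeta\cdot\nabla u$.

\begin{definition}
A \emph{solution} is a divergence-free field $u\in C([0,T);H^{s+1})$ such that
\begin{equation}\label{weak}
\frac{d}{dt}\jap{Au,\zeta}=\jap{Au,[u,\zeta]}
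\end{equation}
for all divergence-free $\zeta\in C_c^\infty(\R^d)$. An index $\nu$ is
\emph{admissible} if $\nu>\frac d2+1$ and $\nu\ge s+1$.
\end{definition}

For admissible $\nu$, every divergence-free $u_0\in H^\nu$ generates a unique local
solution in $C([0,T);H^\nu)$. We recall the reason in Section \ref{sec:global}.

\subsection{Statement of the main theorems}

Set
\begin{equation}\label{exponents}
\kappa=d-2+2s,\qquad \nu_*=\frac{d+1}2+\frac\kappa d,\qquad
s_1=\frac{d-2}{2d-2}<\frac12 .
\end{equation}

\begin{theorem}\label{main}
Let $d\ge2$ and $0<s<\frac d2+1$. There are $\alpha>0$ and a solution
$u\in C([0,1);H^{s+1}\cap C^{1+\alpha})$ of \eqref{EA} with $u(t,0)=0$ and
\begin{equation}\label{rate}
-\partial_du_d(t,0)\ge\frac1{1-t},\qquad 0\le t<1 .
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] If $s>1-\frac d4$, then $u$ can be chosen in $C([0,1);H^\nu)$ for some
admissible $\nu$.
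\item[(b)] If $s>s_1$, then for any given $\alpha<\kappa/d$ and $\nu<\nu_*$, $u$
can be chosen in $C([0,1);H^\nu\cap C^{1+\alpha})$.
\end{enumerate}
\end{theorem}

The upper bound on $s$ is necessary, and when $d=2$ so is the lower bound in (a).
This is the content of the second theorem, whose proof uses only standard tools.

\begin{theorem}\label{global}
Suppose that $s\ge\frac d2+1$, or that $d=2$ and $0<s\le\frac12$. Then for every
admissible $\nu$, all $H^\nu$ solutions of \eqref{EA} are global.
\end{theorem}

\begin{corollary}
Let $d\ge2$ and $s>0$, with $s>\frac14$ if $d=3$. Then \eqref{EA} is globally
solvable in $H^\nu$ for every admissible $\nu$ if and only if $s\ge\frac d2+1$, or
$d=2$ and $s\le\frac12$.
\end{corollary}

\begin{remark}
By \eqref{rate}, the flow $X$ of $u$ satisfies $0<\partial_dX_d(t,0)\le1-t$. In
case (a), the $H^s$ metric on the group of volume-preserving $H^\nu$
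diffeomorphisms is therefore geodesically incomplete.
\end{remark}

\begin{remark}
Theorem \ref{main} includes $d=2$ with arbitrarily small $s>0$, although localized
$C^{1+\alpha}$ solutions of the planar Euler equation are global. The transported
scalar is $\operatorname{curl}Au$, and for $s>0$ it need not be bounded when
$u\in C^{1+\alpha}$.
\end{remark}

\subsection{Previous works}

Without the constraint $\dv u=0$, the corresponding geodesic equation is EPDiff,
and the role of the order $\frac d2+1$ is well understood. Completeness above that
order is proved in \cite{BEK,BV}, and at that order on the circle in \cite{BKP}.
Bauer, Preston and Valletta conjectured that solutions break down at all lower
integer orders \cite{BPV1}. Breakdown of smooth solutions is established for
integer orders in \cite{BPV2} and for non-integer orders in \cite{BH}. These
examples are radial vector fields, so they have no incompressible counterpart.

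For \eqref{EA} with $s=1$, local well-posedness goes back to Shkoller \cite{Sh98},
and Hou and Li \cite{HL} gave a blow-up criterion. Oliver and Shkoller \cite{OS}
proved global existence in the plane when $\operatorname{curl}Au$ is a finite
measure. The three-dimensional problem is recorded as open in \cite{KLMP}. We are
not aware of a published example of blow-up for \eqref{EA} with $s>0$.

For $s=0$ much more is known. Elgindi \cite{E} proved blow-up of swirl-free
$C^{1+\alpha}$ flows in $\R^3$ for small $\alpha$. C\'ordoba, Mart\'inez-Zoroa and
Zheng \cite{CMZ} gave a construction with infinitely many vortex rings. The range
$\alpha<\frac13$ was reached by Shkoller \cite{Sh26}, by Chen (see the account in
\cite{BC}), by Shao, Wei, Zhang and Zhang \cite{SWZZ}, who obtain
$\alpha<1-\frac2d$ in $\R^d$, and by Bang and Cheskidov \cite{BC}. Our exponent
$\kappa/d$ equals $1-\frac2d$ at $s=0$. For blow-up of the Euler equation from
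smooth data, see \cite{OAI,Zheng}.

Our proof relies on three ideas from this literature. The first is the splitting of
the velocity near a hyperbolic point into a cumulative strain and a local error,
due to Kiselev and \v Sver\'ak \cite{KS}. The second is Elgindi's observation
\cite{E} that the strain dominates when the vorticity varies slowly from scale to
scale. The third is the use of a cascade of rings, as in \cite{CMZ,BC}. All the
estimates needed for the construction are proved below.

\subsection{Finite regularity vs.\ smooth data}

Our data are not $C^\infty$, and we make no claim about smooth solutions. We also
do not claim that $\nu_*$ is optimal. When $d=3$ and $0<s\le\frac14$, we obtain
blow-up in $H^{s+1}\cap C^{1+\alpha}$, but not in an admissible Sobolev space.

\subsection{Organization}

Section \ref{sec:setup} introduces the symmetry class and the coordinates. Section
\ref{sec:BS} estimates the velocity generated by one piece of vorticity. Section
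\ref{sec:rings} builds the rings in a given velocity field, and Section
\ref{sec:fixed} finds a field which is generated by its own rings. Theorems
\ref{main} and \ref{global} are proved in Sections \ref{sec:reg} and
\ref{sec:global}.

\subsection{Notation}

We write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$ and $e_r=x'/r$. The operators
$\nabla'$ and $\dv'$ act in $x'$. The space $C^{1+\alpha}$ is the
H\"older--Zygmund space $B^{1+\alpha}_{\infty,\infty}$, and $\jap\eta=1+|\eta|$.
In Sections \ref{sec:setup}--\ref{sec:reg} we assume $0<s<\frac d2+1$, so that
\[
\kappa>0\qquad\text{and}\qquad\beta:=2d-\kappa=d+2-2s>0 .
\]
Unlabelled constants $c,C>0$ depend only on $d$, $s$ and fixed auxiliary
functions. In particular they do not depend on the parameters
$c_0,C_0,\eps,K,\delta$ of Section \ref{sec:rings}.

\section{The Setup}\label{sec:setup}

\subsection{Axisymmetric flows without swirl}

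Call $u$ \emph{symmetric} if $u=u_r(r,z)e_r+u_z(r,z)e_d$, with $u_r$ even and
$u_z$ odd in $z$. Let $q(r,z)$ be Lipschitz and compactly supported in the open
quadrant $\{r,z>0\}$, and extend it oddly in $z$. Define
\begin{equation}\label{BS}
f=r^{d-2}q\,e_r,\qquad \Psi=(-\Delta)^{-1}A^{-1}f,\qquad
u[q]=(\partial_z\Psi,\,-\dv'\Psi).
\end{equation}
Here $f$ and $\Psi$ take values in $\R^{d-1}$ and are odd in both $x'$ and $z$.
The field $u[q]$ is symmetric and divergence-free.

\begin{lemma}\label{kelvin}
Let $u$ be symmetric, divergence-free and continuous in time with values in $C^1$.
Let $q(t)$ be as above and constant along the trajectories of $(u_r,u_z)$. Then
$m=Au[q]$ satisfies $\frac d{dt}\jap{m,\zeta}=\jap{m,[u,\zeta]}$ for all
divergence-free $\zeta\in C_c^\infty$.
\end{lemma}

\begin{proof}
View $m$ as a one-form. Since $f$ is a gradient in $x'$, \eqref{BS} gives
\[
\mathrm dm=\sum_{j<d}f_j\,\mathrm dx_j\wedge\mathrm dz
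=q\,r^{d-2}\,\mathrm dr\wedge\mathrm dz .
\]
The flow of $u$ preserves $r^{d-2}\,\mathrm dr\wedge\mathrm dz$, because
$\dv u=0$. Hence $(\partial_t+\mathcal L_u)m$ is closed, and so is a gradient.
Pair it with $\zeta$.
\end{proof}

\subsection{Passing to logarithmic coordinates}

On the open quadrant we use $y=(\lambda,\eta)\in\R^2$, where
\[
\lambda=-\tfrac1d\log(r^{d-1}z),\qquad\eta=\log\frac rz,\qquad\text{so that}\qquad
r=e^{-\lambda+\eta/d},\quad z=e^{-\lambda-(d-1)\eta/d}.
\]
The \emph{depth} of a point is $\sigma=\sigma(y)=-\log\max(r,z)$. It is a
Lipschitz function of $y$, the difference $\lambda-\sigma$ depends only on $\eta$,
and
\begin{equation}\label{depth}
\lambda-|\eta|\le\sigma\le\lambda-|\eta|/d .
\end{equation}
In these coordinates a symmetric field $u$ becomes
\[
v=(v^\lambda,v^\eta)=\Big(-\frac1d\Big((d-1)\frac{u_r}r+\frac{u_z}z\Big),\
\frac{u_r}r-\frac{u_z}z\Big).
\]
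We write $v[q]$ for the field corresponding to $u[q]$. If $u\in C^1$ is
divergence-free, then
\begin{equation}\label{origin}
v\to(0,\Lambda)\quad\text{as }\sigma\to\infty,\qquad
\Lambda=-\frac d{d-1}\,\partial_zu_z(0).
\end{equation}
We call $\Lambda$ the strain, and write $\Lambda[q]$ when $u=u[q]$. The symbol
$\nabla_y$ denotes derivatives in $y$. These are constant linear combinations of
$r\partial_r$ and $z\partial_z$.

\subsection{The mechanism}

This subsection is only a guide to the proof. A pure strain $v=(0,\Lambda)$ with
$\Lambda>0$ carries a ring along a hyperbola $r^{d-1}z=\rho^d$. A ring of
circulation $\Gamma$ at the point $x$ generates a strain of size
$\Gamma\rho^d|x|^{-\beta}$ at the origin. Precisely because $\beta>0$, this is
largest when the ring turns the corner at $\eta=0$, and it is very small while the
ring is close to the axis.

We arrange that the ring at scale $e^{-k}$ contributes about $\delta e^{\delta k}$
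to the strain during the times $1-t\le Ke^{-\delta k}$. The larger rings together
contribute about $e^{\delta k}$. For small $\delta$, each ring therefore moves
almost as it would in a pure strain.

\section{Estimates for the Biot--Savart Law}\label{sec:BS}

Let $g(\tau)=\Gamma(s)^{-1}\int_0^\tau t^{s-1}e^{-t}\,dt$. Its Laplace transform
at $\xi>0$ is $\xi^{-1}(1+\xi)^{-s}$, so
\begin{equation}\label{heat}
\Psi=\int_0^\infty e^{\tau\Delta}f\;g(\tau)\,d\tau,\qquad
c\min(1,\tau^s)\le g(\tau)\le C\min(1,\tau^s).
\end{equation}

\begin{lemma}\label{positive}
We have $\Lambda[q]=\int_{\R^2}q\,\mathcal K\,dy$, where $\mathcal K>0$. For every
$k\ge0$, $\mathcal K\ge ce^{-\kappa k}$ on the unit ball centered at $(k,0)$.
\end{lemma}

\begin{proof}
The heat kernel $G_\tau$ satisfies
$\partial_i\partial_zG_\tau=x_izG_\tau/(4\tau^2)$ for $i<d$. Hence
\[
-\partial_zu_z(0)=\int_{\R^d}r^{d-1}z\,q\,\mathcal G\,dx,\qquad
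\mathcal G(x)=\int_0^\infty\frac{G_\tau(x)g(\tau)}{4\tau^2}\,d\tau>0 .
\]
Changing variables shows that $\mathcal K$ is a positive multiple of
$e^{-2d\lambda}\mathcal G$. The range $|x|^2\le\tau\le2|x|^2$ gives
$\mathcal G\ge c|x|^{-\beta}$ for $|x|\le20$. Finally, $2d-\beta=\kappa$.
\end{proof}

For a Schwartz function $\Phi$, write $\Phi_h=h^{-d}\Phi(\cdot/h)$.

\begin{lemma}\label{odd}
Let $F$ be odd in $x'$ and in $z$, supported in $\{r\le CR,\ |z|\le CZ\}$, and
bounded by $M$. Then for all $h>0$ and $j\ge0$,
\[
|\Phi_h*F(x)|\le C_{\Phi,j}\,M\,\mathfrak b(h)
\Big(1+\frac{\dist(x,\supp F)}h\Big)^{-j},\qquad
\mathfrak b(h)=\min\Big(1,\frac Rh\Big)^{d}\min\Big(1,\frac Zh\Big)^{2}.
\]
\end{lemma}

\begin{proof}
If $R\le h$, replace $\Phi_h(x-\xi)$ by its odd part in $\xi'$. The mean value
theorem gains a factor $R/h$ and preserves the rapid decay. Do the same in $\xi_d$
if $Z\le h$. For any $J$, the convolution is then at most
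\[
C_{\Phi,J}\,M\min(1,R/h)\min(1,Z/h)\int_{\supp F}h^{-d}(1+|x-\xi|/h)^{-J}\,d\xi .
\]
Take $J=j+2d$ and integrate one variable at a time.
\end{proof}

\begin{proposition}\label{box}
There is $\gamma=\gamma(d,s)>0$ with the following property. Let $0\le n\le d+2$,
$y_0=(\lambda_0,\eta_0)$ and $\sigma_0=\sigma(y_0)$. Suppose that $q$ is supported
in $|y-y_0|\le1$ and that $|\nabla_y^jq|\le e^{\kappa\lambda_0}$ for $j\le n$. Then
$|\Lambda[q]|\le Ce^{-\gamma|\eta_0|}$, and
\[
\big|v[q]-\mathbf 1_{\sigma>\sigma_0}(0,\Lambda[q])\big|
+\sum_{j=1}^n|\nabla_y^jv[q]|\le CE\,e^{-\gamma|\sigma-\sigma_0|}.
\]
Here $E=e^{-\gamma|\eta_0|}$ if $\eta_0\le0$ or $s>s_1$, and $E=e^{\eta_0}$
otherwise.
\end{proposition}

\begin{proof}
Let $(R,Z)$ be the point with coordinates $y_0$. Put $\rho=e^{-\lambda_0}$,
$\rho_0=\max(R,Z)$ and $M=\rho^{-\kappa}R^{d-2}$. Then $R^{d-1}Z=\rho^d$ and
$MR^dZ^2=\rho^\beta$. On $\supp f$ we have $r\asymp R$, $|z|\asymp Z$ and
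$|x|\asymp\rho_0$.

Let $D$ be any product of at most $n$ of the operators $x'\cdot\nabla'$ and
$z\partial_z$. Then $Df$ satisfies the hypotheses of Lemma \ref{odd}, with $CM$ in
place of $M$. Let $H$ be any of the functions $\partial_i\partial_z\Psi_j$,
$i,j<d$.

\emph{Step 1: a uniform bound.} We have
\[
(x'\cdot\nabla')(\Phi_h*f)=\Phi_h*(x'\cdot\nabla'f)+(\dv'(x'\Phi))_h*f,
\]
and a similar identity for $z\partial_z$. Thus
$D\partial_i\partial_ze^{h^2\Delta}f$ is a finite sum of terms
$h^{-2}\Phi_h*D'f$, with $\Phi$ Schwartz and $D'$ of the same type as $D$. By
\eqref{heat} and Lemma \ref{odd},
\begin{equation}\label{Hbound}
|DH(x)|\le C_j\int_0^\infty Mh^{2s}\mathfrak b(h)
\Big(1+\frac{\dist(x,\supp f)}h\Big)^{-j}\frac{dh}h .
\end{equation}
The function $Mh^{2s}\mathfrak b(h)$ is a multiple of $h^{2s}$ below $\min(R,Z)$,
a multiple of $h^{-\beta}$ above $\rho_0$, and a pure power in between. Its value
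at $\rho_0$ is $(\rho/\rho_0)^\beta\le e^{-\beta|\eta_0|/d}$. Its value at
$\min(R,Z)$ is
\[
e^{-\kappa|\eta_0|/d}\quad\text{if }\eta_0\le0,\qquad
e^{-2(d-1)(s-s_1)\eta_0/d}\quad\text{if }\eta_0\ge0 .
\]
The integral in \eqref{Hbound} is at most $C\jap{\eta_0}$ times the larger of the
two values. Hence $|DH|\le CE$ if $\gamma$ is small. We also take
$\gamma<\min(1,\beta/d)$.

\emph{Step 2: away from the support.} Use
$M\mathfrak b(h)\le\rho^\beta h^{-d-2}$ in \eqref{Hbound}. This gives
$|DH|\le C(\rho/|x|)^\beta$ for $|x|\ge C\rho_0$. For $|x|\le\rho_0/C$, let
ordinary derivatives fall on the heat kernel. The same computation gives
$|\nabla^lH|\le C(\rho/\rho_0)^\beta\rho_0^{-l}$ for $l\le d+2$. In particular
$|H(0)|\le Ce^{-\gamma|\eta_0|}$, which bounds $\Lambda[q]$. Together with Step 1,
we obtain for all $x$
\begin{equation}\label{H2}
|DH(x)|\le CE(1+|x|/\rho_0)^{-\beta},\qquad |D(H-H(0))(x)|\le CE|x|/\rho_0 .
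\end{equation}

\emph{Step 3: averaging.} At $x=(re_1,z)$ we have
\[
\frac{u_r}r=\int_0^1\partial_1u_1(\vartheta re_1,z)\,d\vartheta,\qquad
\frac{u_z}z=\int_0^1\partial_zu_z(re_1,\vartheta z)\,d\vartheta .
\]
The integrands are sums of functions $\pm H$, evaluated at points with norm between
$\vartheta|x|$ and $|x|$. Both averages commute with $D$. For $\sigma>\sigma_0$,
use the second bound in \eqref{H2}. For $\sigma\le\sigma_0$, use the first bound
and $\int_0^1(1+\vartheta L)^{-\beta}d\vartheta\le CL^{-\gamma}$.
\end{proof}

\section{Vortex Rings in a Nearly Hyperbolic Field}\label{sec:rings}

\subsection{The class of fields}

Fix $n=d+2$. Let $0<c_0\le\frac18$ and $C_0\ge1$, and let $\eps,K,\delta>0$ satisfy
\begin{equation}\label{params}
\delta\le\eps\le\frac1{100d},\qquad \delta C_0\le1,\qquad c_0K\ge\frac1\eps .
\end{equation}
All five parameters will be chosen in Section \ref{sec:fixed}. For $0\le t<1$, put
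\[
N(t)=\frac1\delta\log\frac K{1-t},\qquad
w(t,\sigma)=e^{\delta\min(\sigma_+,N(t))}
=\min\Big(e^{\delta\sigma_+},\frac K{1-t}\Big).
\]

\begin{definition}
$\V$ is the set of measurable fields $v(t,y)$ on $(0,1)\times\R^2$, of class
$W^{n,\infty}_{\rm loc}$ in $y$, such that almost everywhere
\begin{equation}\label{class}
c_0w\le1+v^\eta\le C_0w,\qquad
|v^\lambda|+\sum_{j=1}^n|\nabla_y^jv|\le\eps c_0w .
\end{equation}
Here $w=w(t,\sigma(y))$.
\end{definition}

Fix $v\in\V$, and let $Y(\tau)=Y(\tau;t,y)$ be its trajectory through $y$ at time
$t$. Along the trajectory, set $\theta(\tau)=\eta(\tau)+\tau$. Then
$\theta'=1+v^\eta>0$, and the second expression in \eqref{class} is at most
$\eps\theta'$. Integration, Gronwall's inequality and induction on $j$ give
\begin{equation}\label{flow}
|\lambda(\tau)-\lambda(t)|\le\eps|\theta(\tau)-\theta(t)|,\qquad
|\nabla_y^jY(\tau)|\le Ce^{C\eps|\theta(\tau)-\theta(t)|}\quad(1\le j\le n).
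\end{equation}
By \eqref{depth} and the first inequality, $\sigma$ is bounded above along each
trajectory. So $v$ is bounded along it, and it exists on all of $[0,1]$.

\subsection{Definition of the rings}

Fix a smooth function $0\le\varphi\le1$, supported in $|y|<1$ and equal to $1$ on
$|y|\le\frac12$. For integers $k\ge0$, put
\[
y_k=(k,0),\qquad I_k=\{\tau\in[0,1):N(\tau)\ge k\},\qquad
|I_k|=\min(1,Ke^{-\delta k}).
\]
Define
\begin{equation}\label{qk}
q_k(t,y)=\delta e^{(\kappa+\delta)k}\int_{I_k}\varphi\big(Y(\tau)-y_k\big)
\big(1+v^\eta(\tau,Y(\tau))\big)\,d\tau,\qquad q=\sum_{k\ge0}q_k .
\end{equation}
Each $q_k$ is nonnegative and constant along trajectories. The integral measures,
on the clock $\theta$, how long the trajectory stays near $y_k$ during $I_k$.

\begin{lemma}\label{support}
If $t<1$ and $y=(\lambda,\eta)\in\supp q_k(t)$, then:
\begin{enumerate}
\item[(i)] $|\lambda-k|\le1+2\eps\jap\eta$ and $|\sigma-k|\le7\jap\eta$;
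\item[(ii)] $\delta(k-N(t))\le9\eps\jap\eta$;
\item[(iii)] $\sigma\ge-CC_0$ and $\eta\le CC_0K$;
\item[(iv)] if $c_0K\delta>4$ and $k>N(t)$, then $\log(1/z)\le N(t)+3$.
\end{enumerate}
In particular, each $q_k$ is supported in a fixed compact subset of the $y$-plane.
\end{lemma}

\begin{proof}
We may assume $q_k(t,y)>0$. Choose $\tau\in I_k$ with $|Y(\tau)-y_k|<1$. Then
$|\theta(\tau)-\theta(t)|\le2\jap\eta$. Since $\theta$ is monotone, for all $t'$
between $t$ and $\tau$ we have
\[
|\eta(t')|\le4\jap\eta,\qquad|\lambda(t')-k|\le1+2\eps\jap\eta,\qquad
|\sigma(t')-k|\le7\jap\eta .
\]
This proves (i).

Put $k'=k-7\jap\eta$. If $k'\le N(t)$, then (ii) holds. Otherwise there is
$t''\in(t,\tau)$ with $N(t'')=k'$. On $[t,t'']$ we have $\sigma\ge k'\ge N$, so
\[
2\jap\eta\ge\theta(t'')-\theta(t)\ge\int_t^{t''}\frac{c_0K}{1-t'}\,dt'
=c_0K\delta\,(k'-N(t)).
\]
Now (ii) follows from \eqref{params}.

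We have $\sigma(\tau)\ge-2$, and $|v|\le CC_0$ wherever $\sigma\le0$. This gives
the first part of (iii). If $t\le\tau$, then $\eta\le\theta(\tau)\le2$. If
$t>\tau$, then \eqref{depth} and \eqref{flow} give $\sigma\le k+2$ on $[\tau,t]$.
In that case $\theta(t)-\theta(\tau)\le CC_0e^{\delta k}|I_k|\le CC_0K$.

In (iv) we have $t<\tau$. On $[t,\tau]$, therefore, $\eta\le2$ and
$\sigma\ge\log(1/z)-2$. Consider
\[
G(t')=\lambda+\tfrac{d-1}d\,\theta-N=\log(1/z)+\tfrac{d-1}d\,t'-N,
\]
which satisfies $G(\tau)\le3$. Whenever $G\ge3$ we have $\sigma\ge N$, and so
\[
G'\ge\Big(\frac12-\eps\Big)\theta'-N'
\ge\Big(\frac{c_0K}4-\frac1\delta\Big)\frac1{1-t'}>0 .
\]
Hence $G(t)\le3$, which proves (iv).

Finally, (i), (iii) and \eqref{depth} give $|\eta|\le C(k+C_0)$, and then (i)
bounds $\lambda$.
\end{proof}

\subsection{Upper and lower bounds}

Put $\widetilde w(t,\sigma)=e^{\delta\min(\sigma_+,\,2N(t)-\sigma)}\le w(t,\sigma)$.
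Both $\log w$ and $\log\widetilde w$ are $\delta$-Lipschitz in $\sigma$.

\begin{lemma}\label{size}
For $0\le j\le n$,
\begin{equation}\label{upper}
\sum_k|\nabla_y^jq_k(t,y)|\le
C\delta\,\widetilde w(t,\sigma)\,e^{\kappa\lambda}e^{C\eps|\eta|}.
\end{equation}
If $k\le N(t)$, $c_0e^{\delta k}\ge\frac18$ and $|y-y_k|\le\frac18$, then
\begin{equation}\label{lower}
q_k(t,y)\ge c\,\delta e^{(\kappa+\delta)k}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{class} and \eqref{flow}, the integrand in \eqref{qk} and its
$y$-derivatives are bounded by $Ce^{C\eps|\eta|}\theta'(\tau)$. They vanish unless
$-1\le\theta(\tau)\le2$. Thus
\[
|\nabla_y^jq_k|\le C\delta e^{(\kappa+\delta)k}e^{C\eps|\eta|}.
\]
By Lemma \ref{support}(i), at most $Ce^{\eps|\eta|}$ indices $k$ contribute, and
they satisfy $e^{\kappa k}\le Ce^{\kappa\lambda+C\eps|\eta|}$. By (i) and (ii),
they also satisfy
\[
\delta k\le\delta\sigma+7\eps\jap\eta,\qquad
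\delta k=2\delta k-\delta k\le\delta(2N(t)-\sigma)+25\eps\jap\eta .
\]
This proves \eqref{upper}.

For \eqref{lower}, let $J$ be the interval of $\tau\in I_k$ with
$|\tau-t|\le\frac1{16}$ and $|\theta(\tau)-\theta(t)|\le\frac1{16}$. It contains
$t$. On $J$ we have $|Y-y_k|\le\frac12$, so $\varphi=1$ and
$w\ge\frac12e^{\delta k}$. If the constraint on $\theta$ is attained, then
$\int_J\theta'\ge\frac1{16}$. Otherwise $|J|\ge\min(Ke^{-\delta k},\frac1{16})$,
and
\[
\int_J\theta'\ge\tfrac12\min\big(c_0K,\tfrac1{16}c_0e^{\delta k}\big)
\ge\tfrac1{256}.\qedhere
\]
\end{proof}

\section{The Fixed Point}\label{sec:fixed}

Let $\{\chi_a\}_{a\in\mathbb Z^2}$ be a smooth nonnegative partition of unity made
of translates of one function, with $\chi_a$ supported in $|y-a|\le1$. Write
$a=(\lambda_a,\eta_a)$ and $\sigma_a=\sigma(a)$. For $v\in\V$ and $q$ as in
\eqref{qk}, define
\[
\T v(t)=\sum_av[\chi_aq(t)] .
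\]

\begin{proposition}\label{fixed}
There are $c_0$ and $C_0$, depending only on $d$ and $s$, such that for every
sufficiently small $\eps$ we can choose $K$ and $\delta$ satisfying \eqref{params}
for which $\T$ has a fixed point in $\V$. If $s>s_1$, we can also require
$c_0K\delta>4$.
\end{proposition}

\begin{proof}
\emph{Step 1: the error.} By \eqref{upper}, the function $\chi_aq(t)/Q_a$
satisfies the hypotheses of Proposition \ref{box}, where
\begin{equation}\label{Qa}
Q_a=C\delta\,\widetilde w(t,\sigma_a)\,e^{C\eps|\eta_a|}.
\end{equation}
Take $\eps$ so small that the exponent $C\eps$ here is at most $\gamma/2$. By Lemma
\ref{support}(iii), only points with $\sigma_a\ge-CC_0$ and $\eta_a\le CC_0K$
contribute. For given integers $i$ and $\eta_a$, exactly one lattice point has
$\sigma_a\in[i,i+1)$. Define the cumulative strain
\[
S(t,\sigma)=\sum_{\sigma_a<\sigma}\Lambda[\chi_aq(t)]\ge0 .
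\]
Sum the estimate of Proposition \ref{box}, first over $\eta_a$ and then over $i$.
For $\delta\le\gamma/2$ this gives
\begin{equation}\label{error}
|\T v-(0,S)|+\sum_{j=1}^n|\nabla_y^j\T v|\le C_1\delta w .
\end{equation}
Here $C_1=C$ if $s>s_1$, and $C_1=Ce^{CC_0K}$ otherwise.

\emph{Step 2: the upper bound for $S$.} The bound on $\Lambda$ in Proposition
\ref{box} holds for every $s$. Hence
\[
S(t,\sigma)\le C\delta\sum_{-CC_0\le i<\sigma}\widetilde w(t,i)
\le C(\delta C_0+w)\le C'w ,
\]
where we summed geometric series over $0\le i\le N(t)$ and over $i>N(t)$. The
constant $C'$ depends only on $d$ and $s$.

\emph{Step 3: the lower bound for $S$.} Suppose that $w(t,\sigma)\ge1/(2c_0)$.
There are at least $1/(2\delta)$ integers $k$ with $w/4\le e^{\delta k}\le w/2$.
They satisfy $0\le k\le\min(\sigma,N(t))-10$ and $c_0e^{\delta k}\ge\frac18$. The
balls $|y-y_k|\le\frac18$ are disjoint, and every $\chi_a$ which meets one of them
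has $\sigma_a<\sigma$. Lemma \ref{positive} and \eqref{lower} give
\[
S(t,\sigma)\ge c\sum_k\delta e^{\delta k}\ge c'w ,
\]
where $c'$ depends only on $d$ and $s$.

\emph{Step 4: choice of parameters.} Set $c_0=\min(c'/2,\frac18)$ and $C_0=C'+2$.
Then
\[
2c_0w\le1+S\le(C_0-1)w
\]
everywhere. Indeed, when $w<1/(2c_0)$ the lower bound follows from $S\ge0$. If
$s\le s_1$, take $K=1/(c_0\eps)$. If $s>s_1$, take $K=\delta^{-2}$. In both cases
$C_1$ is independent of $\delta$. For small $\delta$, then, \eqref{params} holds,
$C_1\delta\le\eps c_0$, and $c_0K\delta>4$ in the second case. By \eqref{error},
$\T$ maps $\V$ into itself.

\emph{Step 5: compactness and continuity.} Give $\V$ the weak-$*$ topology of
$v/w$ in $L^\infty$. It is then convex, compact and metrizable. For small $\delta$
it contains $(0,2c_0\bar w-1)$, where $\bar w$ is a mollification of $w$ in $y$ at
unit scale.

Suppose that $v_i\to v$ in $\V$. The fields are locally uniformly Lipschitz in $y$,
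so their point values are uniformly approximated by local averages. Hence
\[
\int_0^1F(\tau)\,(v_i-v)(\tau,Y(\tau))\,d\tau\to0
\]
for every bounded $F$ and every continuous curve $Y$ on $[0,1]$. By Gronwall's
inequality, the trajectories converge uniformly in time. The integrals \eqref{qk}
then converge pointwise. For each $t$ they converge locally uniformly in $y$, by
\eqref{upper}. Proposition \ref{box} with $n=0$ shows that each term of $\T v_i$
converges, and Steps 1 and 2 provide a summable majorant. Thus $\T v_i\to\T v$
pointwise, and hence in $\V$. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

\section{Regularity of the Solution and Proof of Theorem \ref{main}}\label{sec:reg}

Let $v$ be a fixed point, let $q$ be given by \eqref{qk}, and put
$u_a=u[\chi_aq]$. Fix $t_0<1$ and consider times $t\le t_0$. Constants $C_*$ may
depend on $t_0$ and on all the parameters.

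\subsection{The location of the pieces}

Let $(R,Z)$ be the point with coordinates $a=(\lambda,\eta)$, and suppose that
$\chi_aq(t)\ne0$. By Lemma \ref{support}(iii), $\eta\le C_*$ and $Z\le C_*$. By (i)
and (ii), $\lambda\le C_*+C|\eta|/\delta$. Since $R=Ze^\eta=e^{-\lambda+\eta/d}$,
we obtain
\begin{equation}\label{location}
R\le C_*Z,\qquad C_*^{-1}e^{-B|\eta|}\le R\le C_*e^{-|\eta|},
\end{equation}
with $B=C/\delta$ independent of $t_0$.

If $s>s_1$, we may take $B=1$. Indeed, the rings with $k>N(t)$ lie in
$z\ge1/C_*$ by (iv), and the remaining rings lie in a fixed compact subset of the
$y$-plane. In either case, at most $C_*\jap\eta$ lattice points with a given $\eta$
occur on $[0,t_0]$.

\subsection{The norm of one piece}

For $p\in\{2,\infty\}$, put $b_p=\frac\kappa d-\frac1p$. The inequality $\kappa<2d$
gives $2s-d-\frac1p<b_p<2$.

\begin{lemma}\label{besov}
If $2s-d-\frac1p\le b\le2$, then
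\[
\|u_a(t)\|_{B^{1+d/p+b}_{p,\infty}}\le C_*\,e^{-(b_p-C\eps)|\eta|}R^{-b}.
\]
\end{lemma}

\begin{proof}
Let $f$ correspond to $\chi_aq(t)$ by \eqref{BS}. Put $\rho=e^{-\lambda}$ and
$M=Q_a\rho^{-\kappa}R^{d-2}$. The support of $f$ has measure at most $C\rho^d$.
Since $R\le C_*Z$, we have $|\nabla^jf|\le C_*MR^{-j}$ for $j\le n$.

Let $P_h$ be the Littlewood--Paley projection to frequencies of size $1/h$. Lemma
\ref{odd} gives $\|P_hf\|_\infty\le CM(R/h)^d$, and oddness in $x'$ gives
$\|P_hf\|_1\le CM\rho^dR/h$. By interpolation and the derivative bounds,
\[
\|P_hu_a\|_p\le C_*\,h\min(1,h)^{2s}\,M\rho^{d/p}
\min\Big\{\Big(\frac hR\Big)^n,\ \Big(\frac Rh\Big)^{d-(d-1)/p}\Big\}.
\]
For $h\le1$, multiply by $h^{-1-d/p-b}$. By the assumptions on $b$, the resulting
power of $h$ is nonnegative for $h\le R$ and nonpositive for $h\ge R$. The terms
with $h\ge1$ form a convergent geometric series, because $d-(d-1)/p>1$. The norm is
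therefore at most
\[
C_*M\rho^{d/p}R^{2s-d/p-b}=C_*Q_a(R/\rho)^{\kappa-d/p}R^{-b}
=C_*Q_a\,e^{b_p\eta}R^{-b}.
\]
Now use \eqref{Qa}, together with $\widetilde w\le C_*$ and $\eta\le C_*$.
\end{proof}

\subsection{Summing the pieces}

Observe that $1+\frac d2+b_2=\nu_*$, and that $b_2>0$ exactly when $s>1-\frac d4$.
Also, since $s<\frac d2+1$,
\begin{equation}\label{margin}
\nu_*-(s+1)=\frac{d+1}2-\frac2d-s\Big(1-\frac2d\Big)\ge\frac12 .
\end{equation}

\emph{The case $s>s_1$.} Here $R^{-b}\le C_*e^{b|\eta|}$. Given $b<b_p$ close to
$b_p$, choose $\eps$ at the outset so that $C\eps<b_p-b$. The bounds of Lemma
\ref{besov} are then summable over $a$. Doing this for both values of $p$, we see
that $\sum_au_a$ converges in $H^\nu\cap C^{1+\alpha}$ for any prescribed
$\nu<\nu_*$ and $\alpha<\kappa/d$. By \eqref{margin} we may take $\nu\ge s+1$, and
we may take $\nu$ admissible if $s>1-\frac d4$.

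\emph{The case $s\le s_1$.} Here $d\ge3$ and $s<\frac12$. Choose $\eps$ so that
$C\eps$ is smaller than $\frac14$, than $b_\infty$, and than $b_2$ if $b_2>0$. When
$b_p>0$, the bounds are summable for $0<b<(b_p-C\eps)/B$. This gives convergence in
$C^{1+\alpha}$ for some $\alpha>0$. If $s>1-\frac d4$, it also gives convergence in
$H^\nu$ for some $\nu>\frac d2+1>s+1$. Neither exponent depends on $t_0$.

To obtain $H^{s+1}$ in this case without assuming $b_2>0$, take $p=2$ and
$b=s-\frac d2+\frac14<0$. Then $R^{-b}\le C_*e^{b|\eta|}$ by \eqref{location}, and
$b_2-b\ge\frac14$ by \eqref{margin}. So the sum converges in
$B^{s+5/4}_{2,\infty}\subset H^{s+1}$.

\subsection{End of the proof}

All these sums converge uniformly on $[0,t_0]$. Each $\chi_aq$ is continuous in
time in $L^\infty$ and bounded in $W^{n,\infty}$. By interpolation, each $u_a$ is
continuous in time in the Sobolev and H\"older spaces above. Hence $u=\sum_au_a$
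has the regularity stated in Theorem \ref{main}.

The estimate \eqref{upper} also applies to partial sums in $k$, and only finitely
many $k$ meet a given $\chi_a$. Therefore $u=\sum_ku[q_k]$, with convergence in
$C([0,t_0];H^{s+1})$.

In logarithmic coordinates $u$ is $\T v=v$. So each $q_k$ is transported by $u$,
and Lemma \ref{kelvin} gives
\[
\frac d{dt}\jap{Au[q_k],\zeta}=\jap{Au[q_k],[u,\zeta]}.
\]
Since $[u,\zeta]\in C([0,t_0];H^s)$, we may integrate in time and sum over $k$.
This proves \eqref{weak}.

Finally, $u(t,0)=0$ by symmetry. Let $\sigma\to\infty$ in \eqref{class} and use
\eqref{origin}. For almost every $t$, and then for every $t$ by continuity,
\[
-\partial_zu_z(t,0)\ge\frac{d-1}d\Big(\frac{c_0K}{1-t}-1\Big)\ge\frac1{1-t}.
\]
Theorem \ref{main} is proved.\qed

\section{Global Existence}\label{sec:global}

Let $\nu$ be admissible, and let $u\in C([0,T);H^\nu)$ be a solution. By density,
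\eqref{weak} holds for all divergence-free $\zeta\in H^\nu$.

\begin{lemma}\label{energy}
The norm $\|u\|_{H^s}$ is conserved, and
\[
\|u(t)\|_{H^\nu}^2\le\|u(0)\|_{H^\nu}^2
+C_\nu\int_0^t\|\jap\xi\hat u\|_{L^1}\|u\|_{H^\nu}^2\,dt' .
\]
\end{lemma}

\begin{proof}
For a real, radial, compactly supported multiplier $\mu$, \eqref{weak} gives
\[
\frac d{dt}\jap{Au,\mu(D)u}=2\jap{Au,[u,\mu(D)u]}.
\]
Let $\chi$ be a smooth radial cutoff equal to $1$ near the origin. Take
$\mu=\chi(\xi/L)$ and let $L\to\infty$. Since $[u,u]=0$, the energy is conserved.

Now take $\mu=(1+|\xi|^2)^{\nu-s}\chi(\xi/L)$, and write $\hat u_j=\hat u(\xi_j)$.
The right side is a constant multiple of
\[
\int_{\xi_1+\xi_2+\xi_3=0}A(\xi_1)\mu(\xi_3)
\big[(\hat u_2\cdot\xi_3)(\hat u_1\cdot\hat u_3)
-(\hat u_3\cdot\xi_2)(\hat u_1\cdot\hat u_2)\big].
\]
Let $\Xi=\max_j\jap{\xi_j}$. The two largest frequencies are comparable. By Young's
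inequality, it suffices to bound the integrand, after symmetrization, by
\[
C_\nu\,\min_j\jap{\xi_j}\;\Xi^{2\nu}\,|\hat u_1||\hat u_2||\hat u_3|,
\]
uniformly in $L\ge1$.
\begin{itemize}
\item If $\xi_3$ is the smallest frequency, the bound follows from $2\nu-2s\ge1$.
\item If $\xi_1$ is the smallest, use $\hat u_2\cdot\xi_3=-\hat u_2\cdot\xi_1$ and
$\hat u_3\cdot\xi_2=-\hat u_3\cdot\xi_1$.
\item If $\xi_2$ is the smallest, the second term already has the required size. In
the first term, symmetrize in $\xi_1$ and $\xi_3$. The symbol becomes
$\frac12(A(\xi_1)\mu(\xi_3)-A(\xi_3)\mu(\xi_1))=O(|\xi_2|\,\Xi^{2\nu-1})$.
\end{itemize}
Integrate in time and let $L\to\infty$.
\end{proof}

The same estimate holds for the Fourier truncations of \eqref{EA}. The usual
compactness argument then gives a local $H^\nu$ solution, on a time interval which
depends only on $\|u_0\|_{H^\nu}$. If $u$ and $u-U$ are two such solutions, the
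standard product and commutator estimates give
\[
\frac d{dt}\jap{AU,U}=2\jap{AU,[u,U]}\le C_\nu\|u\|_{H^\nu}\|U\|_{H^s}^2,
\]
so the solution is unique.

\begin{proof}[Proof of Theorem \ref{global}]
It suffices to bound $\|u\|_{H^\nu}$ on bounded time intervals.

Suppose that $s\ge\frac d2+1$. Splitting into low and high frequencies, as in
Brezis and Gallou\"et \cite{BG}, gives
\[
\|\jap\xi\hat u\|_{L^1}\le C_\nu(1+\|u\|_{H^s})\sqrt{\log(e+\|u\|_{H^\nu})}.
\]
Lemma \ref{energy} now gives the bound.

Suppose that $d=2$ and $s\le\frac12$. Put $\nu'=\min(\nu,2+2s)>2$ and
$\varsigma=\nu'-1-2s\in(1-2s,1]$. The scalar
$\omega=\operatorname{curl}Au\in H^\varsigma$ is transported by $u$. It belongs to
$L^p$ for some finite $p>1/s$, and its $L^p$ norm is conserved. Hence
\[
\|\nabla u\|_\infty\le C_p\|\nabla u\|_{W^{2s,p}}\le C_p\|\omega(0)\|_p,
\]
where $W^{2s,p}$ is the Bessel potential space. The flow is therefore bi-Lipschitz
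on bounded time intervals. Interpolation between $L^2$ and $H^1$ bounds $\omega$ in
$H^\varsigma$. Together with conservation of energy, this bounds $u$ in $H^{\nu'}$,
and so it bounds $\|\jap\xi\hat u\|_{L^1}$. Lemma \ref{energy} completes the proof.
\end{proof}

\section{Conclusion}

For solutions of finite regularity, incompressibility does not lower the order at
which a Sobolev metric prevents singularities. The threshold $s=\frac d2+1$ enters
the proof as the order at which a vortex ring stops gaining influence as it
approaches the origin.

Two questions are left by our method. One is whether blow-up occurs in an
admissible Sobolev space when $d=3$ and $0<s\le\frac14$. The other is how far the
regularity of singular solutions can be raised beyond $\nu_*$ for general $d$ and
$s$.

\end{document}
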